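\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\Disc}{\operatorname{Disc}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[Binary cubic forms and short intervals]
{Class numbers of binary cubic forms and the Davenport--Heilbronn theorems in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the number of classes of integral binary cubic forms with discriminant up to $X$ is given by Shintani's two main terms with an error $O(X^{4/7+\epsilon})$. This passes the exponent $3/5$ that Landau's method extracts from the functional equation of the Shintani zeta function. The same error term holds for the number of orders in cubic fields. We deduce that both theorems of Davenport and Heilbronn, on cubic fields and on $3$-torsion in class groups of quadratic fields, are valid in every interval of discriminants $(X,X+H]$ with $X^{4/7+\epsilon}\le H\le X$. The proof rests on a bound of Weyl strength for exponential sums over classes of forms, which we obtain from a mean value estimate for doubly shifted sums.
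\end{abstract}

\maketitle

\section{Introduction}

Let $V_\Z$ be the lattice of binary cubic forms
$$
x(u,v)=x_1u^3+x_2u^2v+x_3uv^2+x_4v^3
$$
with integer coefficients, and let
$$
P(x)=x_2^2x_3^2-4x_1x_3^3-4x_2^3x_4-27x_1^2x_4^2+18x_1x_2x_3x_4
$$
be the discriminant. The group $GL_2$ acts by $(gx)(u,v)=(\det g)^{-1}x((u,v)g)$, and $P(gx)=(\det g)^2P(x)$. Under the Delone--Faddeev correspondence the $GL_2(\Z)$-classes in $V_\Z$ are the isomorphism classes of cubic rings. Discriminants are preserved, stabilizers become automorphism groups, and irreducible forms become orders in cubic fields. See \cite[\S2]{BST}.

Write $a^\pm(n)$ for the number of cubic rings $R$ of discriminant $\pm n$, each counted with weight $1/|\Aut R|$. In \cite{Sh1}, Shintani proved that the series $\sum a^\pm(n)n^{-s}$ continue to $\C$, have poles only at $s=1$ and $s=5/6$, and satisfy a functional equation of degree four. If $\rho^\pm_1$ and $\rho^\pm_{5/6}$ are the residues, one would like to know how small $\theta$ can be in
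\begin{equation}\label{e:theta}
\sum_{n\le X}a^\pm(n)=\rho_1^\pm X+\tfrac65\rho^\pm_{5/6}X^{5/6}+O(X^{\theta+\epsilon}).
\end{equation}
Landau's method gives $\theta=3/5$, as it does for other series of degree four with non-negative coefficients. See \cite{CN}, \cite{LDTT} and \cite[\S3]{BTT}.

The count of irreducible classes goes back to \cite{Da}, where Davenport found the first main term with an error $O(X^{15/16})$. In \cite{Sh2}, Shintani obtained both main terms with an error $O(X^{2/3+\epsilon})$. By sieving Davenport's count, Davenport and Heilbronn \cite{DH} determined the density of cubic fields and the mean of $h_3(D)$, the order of the $3$-torsion subgroup of the class group of $\Q(\sqrt D)$. A power saving in their theorems was found in \cite{BBP}, and the secondary terms in \cite{BST} and \cite{TT1}. In \cite{BTT}, Bhargava, Taniguchi and Thorne reduced both errors to $O(X^{2/3+\epsilon})$, which makes both theorems valid in intervals of length $X^{2/3+\epsilon}$. Ahlquist \cite{Ah} has recently sharpened the error for fields by a better treatment of the forms that are non-maximal at large moduli.

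It is pointed out in \cite{FI} and \cite{LDTT} that cancellation in certain exponential sums would improve on Landau's method. For binary cubic forms, Hough and Lee \cite{HL} found cancellation of a related kind and used it to prove a subconvex bound for Shintani's zeta function. To our knowledge, however, no exponent below $3/5$ has appeared in the literature, either in \eqref{e:theta} or for the length of an interval in which the Davenport--Heilbronn theorems hold.

We will prove \eqref{e:theta} with $\theta=4/7$. Our application requires congruence conditions, so we set these up first. Put $\Gamma=SL_2(\Z)$. For a periodic $\Gamma$-invariant function $\Phi:V_\Z\to\C$, define
\begin{equation}\label{e:adef}
a^\pm(n;\Phi):=\frac12\sum_{\substack{x\in\Gamma\backslash V_\Z\\ P(x)=\pm n}}\frac{\Phi(x)}{|\Gamma_x|},
\qquad
\xi^\pm(s;\Phi):=\sum_{n\ge1}\frac{a^\pm(n;\Phi)}{n^s},
\end{equation}
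where $\Gamma_x$ is the stabilizer of $x$. Call $\Phi$ a \emph{congruence weight} if it is non-negative and comes from a $GL_2(\Z/m\Z)$-invariant function on $V_\Z/mV_\Z$ for some $m\ge1$. In that case $a^\pm(n;\Phi)$ counts cubic rings with weight $\Phi/|\Aut R|$, and in particular $a^\pm(n;1)=a^\pm(n)$. The residues of $\xi^\pm(s;\Phi)$ at $1$ and $5/6$ are denoted by $\rho_1^\pm(\Phi)$ and $\rho_{5/6}^\pm(\Phi)$.

\begin{thm}\label{thm:main}
For any congruence weight $\Phi$, any $\epsilon>0$ and $X\ge1$, we have
$$
\sum_{n\le X}a^\pm(n;\Phi)=\rho_1^\pm(\Phi)X+\tfrac65\rho^\pm_{5/6}(\Phi)X^{5/6}+O_{\Phi,\epsilon}(X^{4/7+\epsilon}).
$$
\end{thm}

The reducible forms can be counted with a smaller error than this, and so the same exponent holds in the problem of Davenport and Shintani. Set $C^+=1$ and $C^-=3$.

\begin{thm}\label{thm:orders}
The number of $GL_2(\Z)$-classes of irreducible forms $x\in V_\Z$ with $0<\pm P(x)\le X$, which is also the number of cubic orders with discriminant in this range, equals
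$$
C^\pm\frac{\pi^2}{72}X+\sqrt{3C^\pm}\,\frac{\zeta(2/3)\Gamma(1/3)(2\pi)^{1/3}}{30\,\Gamma(2/3)}X^{5/6}+O_\epsilon(X^{4/7+\epsilon}).
$$
\end{thm}

In a short interval the passage from rings to fields costs nothing in the exponent.

\begin{thm}\label{thm:short}
Fix $\epsilon>0$. As $X\to\infty$, uniformly for $X^{4/7+\epsilon}\le H\le X$, the number of isomorphism classes of cubic fields $F$ with $X<\pm\Disc F\le X+H$ is
\begin{equation}\label{e:fields}
\Big(\frac{C^\pm}{12\zeta(3)}+o(1)\Big)H.
\end{equation}
In the same range, with $D$ running over fundamental discriminants,
\begin{equation}\label{e:torsion}
\sum_{X<\pm D\le X+H}h_3(D)=\Big(\frac{3+C^\pm}{\pi^2}+o(1)\Big)H.
\end{equation}
\end{thm}

Thus $h_3(D)$ has its Cohen--Lenstra mean, $4/3$ for $D>0$ and $2$ for $D<0$, in each of these intervals. As usual, this gives information on the indivisibility of class numbers.

\begin{cor}\label{cor:main}
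Let $X$ and $H$ be as in Theorem \ref{thm:short}. Among the quadratic fields with $X<|D|\le X+H$, a proportion at least $5/6-o(1)$ of the real ones, and at least $1/2-o(1)$ of the imaginary ones, have class number prime to $3$.
\end{cor}

We do not expect $4/7$ to be the true exponent, and it would be very interesting to reach $1/2$. Nor do we improve the error term for the number of all cubic fields up to $X$, where the main loss comes from the sieve.

\subsection{Exponential sums and an outline of the argument}
Write $e(z)=e^{2\pi iz}$. The functional equation turns the error in Theorem \ref{thm:main} into sums of class numbers twisted by $e(cn^{1/4})$. Landau's exponent results from bounding these sums trivially. Most of our work goes into the following replacement for the trivial bound $B^{4+\epsilon}$.

\begin{prop}\label{prop:exp}
Let $\Psi:V_\Z\to\C$ be periodic and $\Gamma$-invariant, and let $U\in C_c^\infty(0,\infty)$. For $B\ge1$ and real $T$ with $|T|\ge B^{12/5}$, we have
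$$
\sum_{n\ge1}a^\pm(n;\Psi)\,U\Big(\frac{n^{1/4}}B\Big)e\Big(\frac{Tn^{1/4}}B\Big)\ll_{\Psi,U,\epsilon}B^{2+\epsilon}|T|^{2/3}.
$$
\end{prop}

The left side is an average over $\Gamma\backslash SL_2(\R)$ of sums over four-dimensional lattices, with phase proportional to $f=|P|^{1/4}$. This is Shintani's unfolding, or equivalently Bhargava's averaging over fundamental domains \cite[\S5]{BST}. The idea of applying van der Corput's method to such lattice sums is due to Hough and Lee \cite{HL}. Differencing in several variables was used for lattice points in convex bodies by M\"uller \cite{Mu}.

We cut each lattice sum into boxes of side $M=B|T|^{-1/3}$, on which the phase is essentially quadratic. Following Weyl, the square of the sum over the box at $Bx$ is majorized by a sum over two shifts $h$ and $l$, with phase $TB^{-2}\partial_h\partial_lf(x)$. We then average over the real parameter $x$. The only shifts that survive are those for which $\partial_h\partial_lf$ nearly has a critical point. Two explicit computations show that such shifts are rare and that their critical points are never totally degenerate. The outcome is square root cancellation in the boxes, in mean square. The lattices become skew in the cusp, but the resulting loss is exactly offset by the measure of the cusp.

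\subsection{A roadmap}
Section \ref{s:review} records the facts that we quote. In Section \ref{s:voronoi} we deduce Theorem \ref{thm:main} from Proposition \ref{prop:exp}, and in Section \ref{s:unfold} we reduce that proposition to an estimate for a single lattice. The two computations with $f$ occupy Section \ref{s:deriv}, and the lattice estimate is proved in Section \ref{s:shift}. Theorem \ref{thm:orders} is proved in Section \ref{s:red}, and Theorem \ref{thm:short} and its corollary in Section \ref{s:sieve}.

We identify $V=V_\Z\otimes\R$ with $\R^4$, write $|\cdot|$ for the maximum norm, and put $V^\pm=\{x\in V:\pm P(x)>0\}$. The value of $\epsilon>0$ is small, and may change from one estimate to the next unless it has been fixed.

\section{A review of Shintani zeta functions and cubic rings}\label{s:review}

The first result is due to Shintani \cite{Sh1} for $\Phi=1$, and to Datskovsky and Wright \cite{DW} and F.~Sato \cite{Sa} in general. See also \cite[\S4]{TT2} and \cite[\S2]{BTT}. We suppress the values of the constants, which play no role here.

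\begin{prop}\label{prop:FE}
Let $\Phi$ be a congruence weight and fix a sign. The series $\xi^\pm(s;\Phi)$ converges absolutely for $\Re s>1$. It continues to $\C$, with at most simple poles at $1$ and $5/6$ and no others, and has polynomial growth in vertical strips. There are $Q>0$ and periodic $\Gamma$-invariant functions $\Psi,\Psi'$ on $V_\Z$ such that
\begin{equation}\label{e:FE}
\xi^\pm(1-s;\Phi)=Q^{-s}\gamma(s)\big(\sin(2\pi s)\,\xi^\pm(s;\Psi)+\sin(\pi s)\,\xi^\mp(s;\Psi')\big),
\end{equation}
where $\gamma(s)=\Gamma(s)^2\Gamma(s-\frac16)\Gamma(s+\frac16)$.
\end{prop}

Here $\Psi$ and $\Psi'$ are constant multiples of the finite Fourier transform of $\Phi$. They are supported on the dual lattice, which is identified with the set of forms with $3\mid x_2$ and $3\mid x_3$. The convergence for $\Phi=1$ shows that every periodic $\Gamma$-invariant $\Psi$ satisfies
\begin{equation}\label{e:trivial}
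\sum_{n\le N}|a^\pm(n;\Psi)|\ll N^{1+\epsilon}.
\end{equation}

The following arithmetic facts are used only in the last two sections.

\begin{enumerate}
\item[(R1)] The indicator function of the rings that are maximal at $p$ is a congruence weight modulo $p^2$. So is that of the rings that are maximal and not totally ramified at $p$. See \cite[\S\S3--4]{BST}.
\item[(R2)] A cubic ring that is not maximal at $p$ either has index $p$ in a cubic ring $R'$, or equals $\Z+pR'$ for some cubic ring $R'$. A cubic ring $R'$ has at most $3$ subrings of index $p$, unless $R'=\Z+pR''$, when it has $p+1$. See \cite[\S3]{BST}.
\item[(R3)] A non-cyclic cubic field $F$ has discriminant $k^2D$, with $D$ fundamental. Its Galois closure is a cyclic cubic extension of $\Q(\sqrt D)$ of conductor $k$, and the primes dividing $k$ are those totally ramified in $F$. There are exactly $(h_3(D)-1)/2$ cubic fields of discriminant $D$. See \cite{Ha}.
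\item[(R4)] There are $O(X^{1/2})$ cubic orders with $|\Disc|\le X$ that have a non-trivial automorphism. See \cite{BS}.
\end{enumerate}

\section{Relating the counting function to exponential sums}\label{s:voronoi}

Fix a congruence weight $\Phi$ and a sign. Abbreviate $a(n)=a^\pm(n;\Phi)$, $\rho_1=\rho_1^\pm(\Phi)$ and $\rho_{5/6}=\rho_{5/6}^\pm(\Phi)$, and put $b(n)=a^\pm(n;\Psi)$, with $\Psi$ as in \eqref{e:FE}. We start from a summation formula of the classical type found in \cite{CN} and \cite{FI}.

\begin{prop}\label{prop:voronoi}
There are constants $\kappa>0$ and $c_{j,\sigma}$ with the following property. If $X\ge1$ and $W$ is smooth, bounded by $1$ and supported in $[X/4,2X]$, then
\begin{multline}\label{e:voronoi}
\sum_na(n)W(n)=\int W(y)\big(\rho_1+\rho_{5/6}y^{-1/6}\big)\,dy\\
+\sum_{j=0}^3\sum_{\sigma=\pm1}c_{j,\sigma}\sum_nb(n)\int W(y)(ny)^{-\frac38-\frac j4}e\big(\sigma\kappa(ny)^{1/4}\big)\,dy+O(1).
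\end{multline}
\end{prop}

\begin{proof}
Let $\tilde W(s)=\int W(y)y^{s-1}dy$. By Mellin inversion and a shift of contour, the left side equals the first term on the right plus
$$
\frac1{2\pi i}\int_{(6/5)}\xi^\pm(1-s;\Phi)\tilde W(1-s)\,ds.
$$
We insert \eqref{e:FE}. On the line $\Re s=6/5$ both Dirichlet series and $\tilde W(1-s)$ are $O(1)$. Stirling's expansion gives constants $c_j$ such that, on this line,
$$
\gamma(s)=4^{-4s}\sum_{j=0}^3c_j\Gamma\big(4s-\tfrac32-j\big)+O\big(|s|^{-6/5}e^{-2\pi|\Im s|}\big).
$$
The error here contributes $O(1)$, and so does the whole term with $\sin\pi s$.

In the $j$th remaining term put $z=4s-\frac32-j$. Then $\Re z>0$, and $\sin2\pi s$ is a linear combination of $e^{i\pi z/2}$ and $e^{-i\pi z/2}$. We expand $\xi^\pm(s;\Psi)$ and use the identity
$$
\frac1{2\pi i}\int_{(c)}\Gamma(z)e^{i\sigma\pi z/2}\Big(\int G(v)v^{-z}dv\Big)dz=\int G(v)e^{i\sigma v}dv
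$$
in the variable $v=(4^4Qny)^{1/4}$. The identity holds for $c>0$ and $G\in C_c^\infty(0,\infty)$. It is the limit, as $\vartheta\to\sigma\pi/2$, of the Mellin inversion formula for $\exp(-e^{-i\vartheta}v)$ with $|\vartheta|<\pi/2$, integrated against $G$. This gives \eqref{e:voronoi}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}, given Proposition \ref{prop:exp}}
Fix a small $\epsilon>0$, let $X$ be large, and put $Z=X^{3/7-2\epsilon}$. Let $W$ be a smooth majorant or minorant of the indicator function of $(X/2,X]$, with values in $[0,1]$. We require that $W$ agree with the indicator function outside two intervals of length $X/Z$, and that $W^{(i)}\ll_i(Z/X)^i$. The first term on the right of \eqref{e:voronoi} is then
\begin{equation}\label{e:mainterm}
\int_{X/2}^X\big(\rho_1+\rho_{5/6}y^{-1/6}\big)\,dy+O(X/Z).
\end{equation}

In the other terms substitute $y=Xv^4$ and write $\tau_n=\kappa(nX)^{1/4}$. The integral becomes a constant times
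$$
X\tau_n^{-\frac32-j}\int W_j(v)e(\sigma\tau_nv)\,dv,\qquad W_j(v)=v^{\frac32-j}W(Xv^4).
$$
Here $W_j$ is supported on $v\asymp1$, and $\|W_j^{(i)}\|_1\ll_iZ^{i-1}$ for $i\ge1$. Split the sum over $n$ by a smooth partition of unity $U_0(n^{1/4}/B)$, with $B=1,2,4,\dots$. By repeated integration by parts and \eqref{e:trivial}, the pieces with $BX^{1/4}>ZX^\epsilon$ contribute $O(1)$ in total.

In each of the other $O(\log X)$ pieces we integrate by parts once. With $U(y)=y^{-5/2-j}U_0(y)$, the piece is
$$
\ll X(BX^{1/4})^{-5/2}\sup_{|T|\asymp BX^{1/4}}\Big|\sum_nb(n)U\Big(\frac{n^{1/4}}B\Big)e\Big(\frac{Tn^{1/4}}B\Big)\Big|.
$$
Since $B\le X^{5/28-\epsilon}$, we have $|T|\ge B^{12/5}$. Proposition \ref{prop:exp} therefore bounds the piece by
$$
X^{1+\epsilon}B^2(BX^{1/4})^{-11/6}=X^{1/2+\epsilon}(BX^{1/4})^{1/6}\le X^{\frac12+\frac1{14}+\epsilon}.
$$
As $a(n)\ge0$, it follows that $\sum_{X/2<n\le X}a(n)$ equals the integral in \eqref{e:mainterm} up to $O(X^{4/7+2\epsilon})$. Summing over dyadic intervals proves the theorem. \qed

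\section{Unfolding to obtain sums over skew lattices}\label{s:unfold}

Fix a sign and let $f=|P|^{1/4}$ on $V^\pm$. This function is homogeneous of degree one and invariant under $SL_2(\R)$. Let $\cW$ be a family of smooth functions, all supported in one compact subset of $V^\pm$, whose derivatives of each order are uniformly bounded. For $t\ge1$ let
$$
L_t=t^3\Z\times t\Z\times t^{-1}\Z\times t^{-3}\Z,
$$
a lattice of covolume one. Given $w\in\cW$, $z\in V$ and parameters
\begin{equation}\label{e:params}
1\le M\le B^{1/5},\qquad T=(B/M)^3,
\end{equation}
we consider the sums
\begin{equation}\label{e:St}
S(t):=\sum_{y\in z+L_t}w(y/B)\,e\big(Tf(y/B)\big).
\end{equation}
In this section we derive Proposition \ref{prop:exp} from the next statement, whose proof is given in Section \ref{s:shift}.

\begin{prop}\label{prop:lattice}
Assume \eqref{e:params}. For $1\le t\le M$ we have
$$
S(t)\ll_{\cW,\epsilon}B^{4+\epsilon}t^2M^{-2}.
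$$
\end{prop}

\subsection{The average over a fundamental domain}
Let $\Sigma$ be the sum in Proposition \ref{prop:exp}, and let $m$ be a period of $\Psi$. By conjugating we may take $T>0$. In view of \eqref{e:trivial} we may also suppose that $B$ is large and that $mT\le B^3$.

The group $G=SL_2(\R)$ acts transitively, with finite stabilizers, on each level set of $f$ in $V^\pm$. We can therefore choose $w_0\in C_c^\infty(V^\pm)$ such that $\int_Gw_0(g^{-1}y)\,dg=U(f(y))$ for all $y\in V^\pm$. Unfolding each $\Gamma$-orbit gives
\begin{equation}\label{e:unfold}
2\Sigma=\int_{\Gamma\backslash G}\ \sum_{x\in V_\Z}\Psi(x)\,w_0(g^{-1}x/B)\,e\big(Tf(x/B)\big)\,dg.
\end{equation}
A fundamental domain is contained in the set of
$$
g=\begin{pmatrix}1&0\\ \nu&1\end{pmatrix}\alpha_tk,\qquad
\alpha_t=\begin{pmatrix}t^{-1}&0\\0&t\end{pmatrix},\qquad
|\nu|\le\tfrac12,\quad t\ge\tfrac12,\quad k\in SO(2),
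$$
on which $dg=t^{-3}\,d\nu\,dt\,dk$. Every such $g$ can be written as $\alpha_{\max(t,1)}g_0$, with $g_0$ in a fixed compact set. In particular the range $t<1$ can be treated as if $t$ were $1$.

Note that $\alpha_t^{-1}V_\Z=L_t$. Split the sum in \eqref{e:unfold} into classes modulo $m$, and put $y=m^{-1}\alpha_t^{-1}x$. Each class gives a bounded multiple of a sum \eqref{e:St}, with $z\in m^{-1}L_t$, with $w(y)=w_0(mg_0^{-1}y)$, and with $mT$ in place of $T$. We rename $mT$ as $T$ and put $M=BT^{-1/3}$, so that \eqref{e:params} holds. As $B^2T^{2/3}=B^4M^{-2}$, it remains to show that
\begin{equation}\label{e:goal}
\sup|S(1)|+\int_1^\infty\sup|S(t)|\,\frac{dt}{t^3}\ll B^{4+\epsilon}M^{-2},
\end{equation}
where the suprema are over the $z$ and $w$ just described.

\subsection{The three ranges of $t$}
For $t\le M$, Proposition \ref{prop:lattice} gives a contribution $\ll B^{4+\epsilon}M^{-2}(1+\log M)$.

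For $M\le t\le B/M^2$ we count the terms. This gives $S(t)\ll B^4+B^3t^3$, and the contribution is $\ll B^4M^{-2}$.

Finally, let $t\ge B/M^2$. Then $t^3\ge B^{9/5}$ and $Bt^3\ge B^{2/5}T$. Since $y_1\in m^{-1}t^3\Z$ and $|y|\ll B$, every non-zero term has $y_1=0$. At points $x$ with $x_1=0$ we have
$$
P(x)=x_2^2(x_3^2-4x_2x_4),\qquad \partial P/\partial x_4=-4x_2^3.
$$
If such a point lies in the support of $w$, it follows that $|x_2|\asymp1$ and $|\partial f/\partial x_4|\asymp1$. In particular $S(t)=0$ unless $t\ll B$, because $y_2\in m^{-1}t\Z$. For fixed $y_2$ and $y_3$, Poisson summation bounds the sum over $y_4$ by
$$
Bt^3\sum_{j\in\Z}\Big|\int w(x)\,e\big(Tf(x)-jBt^3x_4\big)\,dx_4\Big|,\qquad x=(0,y_2/B,y_3/B,x_4).
$$
The derivative of the phase is $\gg(1+|j|)T$ in absolute value, and its higher derivatives are $O(T)$. Hence $S(t)\ll_AB^{-A}$ for every $A$.

This proves \eqref{e:goal}, and with it Proposition \ref{prop:exp}.

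\section{The third and fourth derivatives of $|P|^{1/4}$}\label{s:deriv}

For $x\in V^\pm$ and $h,l\in V$, write
$$
f''_x(h,l)=\partial_h\partial_lf(x)\in\R,\qquad f'''_x(h,l)=\nabla\partial_h\partial_lf(x)\in\R^4.
$$
Both are bilinear in $(h,l)$. The two non-degeneracy properties that we need are as follows.

\begin{prop}\label{prop:deriv}
Let $\cK\subset V^\pm$ be compact. Uniformly for $x\in\cK$:
\begin{enumerate}
\item[(a)] if $|h|=|l|=1$, then some partial derivative of $\partial_h\partial_lf$ of order one or two is $\gg1$ in absolute value at $x$;
\item[(b)] for $0<\delta\ll1$, we have
$$
\vol\big\{(h,l)\in V^2:\ |h|,|l|\le1,\ |f'''_x(h,l)|\le\delta\big\}\ll_\epsilon\delta^{4-\epsilon}.
$$
\end{enumerate}
\end{prop}

\subsection{The Taylor expansion}
The discriminant of $au^3+3bu^2v+3cuv^2+dv^3$ is $-27\Delta$, where
$$
\Delta=a^2d^2-6abcd+4ac^3+4b^3d-3b^2c^2.
$$
Near $u^3+v^3$ we use the coordinates $(r,s,b,c)$, with $a=1+r+s$ and $d=1+r-s$. Put $q=s^2+3bc$. When $r=0$,
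$$
\Delta=1-2q+4(b^3+c^3)+\big(s^4+6s^2bc+4s(c^3-b^3)-3b^2c^2\big).
$$
We expand the fourth root and restore $r$ by homogeneity. The terms of degree three and four in $\Delta^{1/4}$ are then
\begin{align}
F_3&=\tfrac12rq+b^3+c^3,\label{e:F3}\\
F_4&=-\tfrac12r^2q-2r(b^3+c^3)-\tfrac18s^4-\tfrac34s^2bc-\tfrac{33}8b^2c^2+s(c^3-b^3).\label{e:F4}
\end{align}

Every $x\in V^\pm$ is equivalent to $u^3+v^3$ under $GL_2(\C)$. Thus the Taylor series of $f/f(x)$ at $x$ is obtained from that of $\Delta^{1/4}$ by an invertible complex linear change of variables. We may therefore check statements about vanishing and rank on $F_3$ and $F_4$, provided that we allow complex vectors.

\subsection{Proof of Proposition \ref{prop:deriv}(a)}
By compactness, it suffices to show that an operator $\mathcal D=\partial_h\partial_l$ with $h,l\ne0$ cannot annihilate both $F_3$ and $F_4$. Such an operator is non-zero. Write it as $\sum_{i,j}\beta_{ij}\partial_i\partial_j$, with $\beta$ symmetric and $i,j\in\{r,s,b,c\}$. From \eqref{e:F3},
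$$
\mathcal DF_3=(\beta_{ss}+3\beta_{bc})r+2\beta_{rs}s+(3\beta_{rc}+6\beta_{bb})b+(3\beta_{rb}+6\beta_{cc})c.
$$
If this vanishes, then
\begin{equation}\label{e:beta}
\beta_{ss}=-3\beta_{bc},\qquad\beta_{rs}=0,\qquad\beta_{rc}=-2\beta_{bb},\qquad\beta_{rb}=-2\beta_{cc}.
\end{equation}
Using these relations and \eqref{e:F4}, we find that
\begin{multline*}
\mathcal DF_4\big|_{r=0}=-\beta_{rr}(s^2+3bc)+\beta_{bc}\big(3s^2-\tfrac{57}2bc\big)
+\beta_{bb}\big(\tfrac{63}4c^2-6sb\big)+\beta_{sc}(6c^2-3sb)\\
+\beta_{cc}\big(\tfrac{63}4b^2+6sc\big)-\beta_{sb}(6b^2+3sc).
\end{multline*}
The six quadratic forms in parentheses are linearly independent. If $\mathcal DF_4=0$, their six coefficients vanish, and \eqref{e:beta} then gives $\mathcal D=0$, a contradiction. \qed

\subsection{Proof of Proposition \ref{prop:deriv}(b)}
Let $J_x(h)$ be the determinant of the linear map $l\mapsto f'''_x(h,l)$. It is a real quartic form in $h$. Up to a non-zero constant and a complex change of variables, it is the Hessian determinant of $F_3$, namely
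$$
\det\begin{pmatrix}
0&s&\frac32c&\frac32b\\
s&r&0&0\\
\frac32c&0&6b&\frac32r\\
\frac32b&0&\frac32r&6c
\end{pmatrix}=\tfrac94J,\qquad J=r^2(s^2+3bc)-6r(b^3+c^3)-16s^2bc.
$$

\begin{lem}\label{lem:rank}
The matrix of second derivatives of $J$ has rank at least $2$ at every non-zero point of $\C^4$.
\end{lem}

\begin{proof}
The second derivatives are
\begin{gather*}
J_{rr}=2(s^2+3bc),\quad J_{rs}=4rs,\quad J_{rb}=6rc-18b^2,\quad J_{rc}=6rb-18c^2,\\
J_{ss}=2r^2-32bc,\quad J_{sb}=-32sc,\quad J_{sc}=-32sb,\\
J_{bb}=-36rb,\quad J_{cc}=-36rc,\quad J_{bc}=3r^2-16s^2.
\end{gather*}
Suppose that the rank is at most one, and put $\mu=16bc$ and $\sigma=16s^2$. The relations $J_{bb}J_{cc}=J_{bc}^2$, $J_{rr}J_{ss}=J_{rs}^2$ and $J_{ss}J_{bc}=J_{sb}J_{sc}$ read
\begin{equation}\label{e:minors}
\begin{gathered}
81r^2\mu=(3r^2-\sigma)^2,\qquad(\sigma+3\mu)(r^2-\mu)=4r^2\sigma,\\
(r^2-\mu)(3r^2-\sigma)=2\sigma\mu.
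\end{gathered}
\end{equation}
If $r=0$, these give $\sigma=\mu=0$, and so $J_{rr}=0$. The rank condition then forces $J_{rb}=J_{rc}=0$. Hence $b=c=0$, and the point is the origin.

Otherwise we scale so that $r=1$. The last two equations in \eqref{e:minors} become
$$
\sigma(3+\mu)=3\mu(1-\mu),\qquad\sigma(1+\mu)=3(1-\mu),
$$
and together they imply $\sigma(\mu^2-3)=0$. If $\sigma=0$ then $\mu=1$, and the first equation in \eqref{e:minors} says that $81=9$. If $\mu^2=3$ then $3-\sigma=6\mu/(1+\mu)$. The first equation now says that $9(4+2\mu)=4\mu$, so that $\mu=-18/7$. Both cases are impossible.
\end{proof}

Fix $0<\theta<1$. We claim that $|J_x|^{-\theta}$ is integrable near each real $h\ne0$. This is clear if $\nabla J_x(h)\ne0$. If $h$ is a critical point, Lemma \ref{lem:rank} and the Morse lemma with parameters provide local coordinates in which
$$
J_x=\pm\eta_1^2\pm\eta_2^2+\chi(\eta_3,\eta_4).
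$$
The integral of $|\pm\eta_1^2\pm\eta_2^2+\chi|^{-\theta}$ over $|\eta_1|,|\eta_2|\le1$ is bounded independently of $\chi\in\R$, and the claim follows. Since $J_x$ is homogeneous of degree $4$ in four variables, we conclude that
$$
\int_{|h|\le1}|J_x(h)|^{-\theta}\,dh<\infty.
$$
The bound is uniform on $\cK$. Indeed, each $x\in\cK$ is the image of a fixed point of $V^\pm$ under some $g$ in a compact subset of $GL_2(\R)$, and $f(gy)=|\det g|^{1/2}f(y)$.

For fixed $h$, the set of $l$ with $|l|\le1$ and $|f'''_x(h,l)|\le\delta$ has volume
$$
\ll\min\big(1,\delta^4/|J_x(h)|\big)\le\delta^{4\theta}|J_x(h)|^{-\theta}.
$$
Integrating over $h$, with $\theta=1-\epsilon/4$, proves (b). \qed

\section{An average estimate for doubly shifted sums}\label{s:shift}

We keep the notation of Section \ref{s:unfold}, with $1\le t\le M$. Proposition \ref{prop:lattice} is trivial for bounded $M$, so we suppose that $M$, and hence $B$, is large. Put
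$$
\lambda=T/B^2=B/M^3,\qquad\text{so that}\qquad\lambda\ge M^2.
$$
Let $\cK\subset V^\pm$ be a compact neighborhood of the common support of $\cW$. Choose a non-negative $\psi\in C_c^\infty(V^\pm)$ that equals $1$ on $\cK$, and a compact neighborhood $\cK'\subset V^\pm$ of $\supp\psi$. Define
$$
I(h,l):=\int\psi(x)\,e\big(\lambda f''_x(h,l)\big)\,dx,\qquad
\mathcal I:=\sum_{\substack{h,l\in L_t\\|h|,|l|\le M}}|I(h,l)|.
$$
We will establish the following two bounds.

\begin{prop}\label{prop:weyl}
We have $|S(t)|^2\ll(B/M)^8\min(1,Mt^{-3})\,\mathcal I$.
\end{prop}

\begin{prop}\label{prop:mean}
We have $\mathcal I\ll M^\epsilon(t^4M^4+t^7M^3)$.
\end{prop}

Together they give $|S(t)|^2\ll B^{8+\epsilon}t^4M^{-4}$, which is Proposition \ref{prop:lattice}.

\subsection{Proof of Proposition \ref{prop:weyl}}
Let $\omega$ be smooth and supported in $[-\frac12,\frac12]^4$, with $\int\omega=1$. Then
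$$
S(t)=\Big(\frac BM\Big)^4\int_VS_x\,dx,\qquad
S_x:=\sum_{y\in z+L_t}\omega\Big(\frac{y-Bx}M\Big)w(y/B)\,e\big(Tf(y/B)\big).
$$
The sum $S_x$ vanishes unless $x\in\cK$ and $Bx_1$ is within $M$ of $z_1+t^3\Z$. As $t^3\le B$, such $x$ form a set of volume $\ll\min(1,Mt^{-3})$. By Cauchy--Schwarz it is enough to prove that
\begin{equation}\label{e:meansq}
\int_\cK|S_x|^2\,dx\ll\mathcal I.
\end{equation}

Write $y=Bx+k$, and expand $Tf(x+k/B)$ to second order in $k$. Because $T(M/B)^3=1$, the remainder has bounded derivatives of every order as a function of $k/M$. We absorb it into the weight and obtain
$$
S_x=\sum_{k\in z-Bx+L_t}W_x(k/M)\,e\big(\Lambda_x(k)+\tfrac12\lambda f''_x(k,k)\big).
$$
Here $\Lambda_x$ is real and affine, and $W_x$ is supported in $[-\frac12,\frac12]^4$ and has uniformly bounded derivatives. Let $A_x$ be the matrix of the bilinear form $\lambda f_x''$, and let $L_t^*$ be the dual lattice of $L_t$. Opening the square and applying Poisson summation in $k$, we get
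\begin{align*}
|S_x|^2&\le\sum_{\substack{h\in L_t\\|h|\le M}}\Big|\sum_kW_x\Big(\frac{k+h}M\Big)\overline{W_x\Big(\frac kM\Big)}\,e(k\cdot A_xh)\Big|\\
&\ll M^4\sum_{\substack{h\in L_t\\|h|\le M}}\ \sum_{k^*\in L_t^*}\big(1+M|A_xh-k^*|\big)^{-6}.
\end{align*}

Let $F$ be the convolution of $(1+|\cdot|)^{-6}$ with a non-zero, non-negative Schwartz function whose Fourier transform is supported in $[-1,1]^4$. Then $F\asymp(1+|\cdot|)^{-6}$, while $\widehat F$ is bounded and supported in $[-1,1]^4$. A second use of Poisson summation yields
$$
|S_x|^2\ll M^4\sum_{\substack{h\in L_t\\|h|\le M}}\ \sum_{k^*\in L_t^*}F\big(M(A_xh-k^*)\big)
=\sum_{\substack{h,l\in L_t\\|h|,|l|\le M}}\widehat F(l/M)\,e\big(\lambda f''_x(h,l)\big).
$$
The right side is non-negative for every $x\in V^\pm$. Integrating it against $\psi$ gives \eqref{e:meansq}. \qed

\subsection{The integral $I(h,l)$}

\begin{lem}\label{lem:osc}
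Let $1\le|h|,|l|\le M$ and put $p=|h||l|$. Then
\begin{equation}\label{e:osc1}
I(h,l)\ll M^{\epsilon-1}p^{-1/2}.
\end{equation}
If in addition $p\ge tM$, then
\begin{equation}\label{e:osc2}
I(h,l)\ll\frac{M^\epsilon}{tM}\vol\big\{x\in\cK':|f'''_x(h,l)|\le2tM\big\}+M^{-10}.
\end{equation}
\end{lem}

\begin{proof}
Let $\phi(x)=f''_x(h,l)/p$, which has bounded derivatives on $\cK'$. Put
$$
E(\delta)=\{x\in\cK':|\nabla\phi(x)|\le\delta\},\qquad\delta_0=M^{\epsilon-1}p^{-1/2}.
$$
Split the integral by a smooth function of $\nabla\phi/\delta_0$ into one part supported in $E(\delta_0)$ and another supported where $|\nabla\phi|\ge\delta_0/2$. In the second part, each integration by parts along $\nabla\phi$ saves a factor $\lambda p\delta_0^2\ge M^{2\epsilon}$. Therefore
\begin{equation}\label{e:osc3}
I(h,l)\ll\vol\big(E(\delta_0)\cap\supp\psi\big)+M^{-10}.
\end{equation}

Next we show that, for $\delta_0\le\delta\le1$,
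\begin{equation}\label{e:osc4}
\vol\big(E(\delta_0)\cap\supp\psi\big)\ll\frac{\delta_0}\delta\vol E(2\delta).
\end{equation}
Tile $V$ by cubes of side $c\delta$, where $c>0$ is a small constant. Any cube that meets $E(\delta_0)\cap\supp\psi$ lies in $E(2\delta)$. Since $\delta_0$ is small, Proposition \ref{prop:deriv}(a) supplies $i,j$ with $|\partial_i\partial_j\phi|\gg1$ at one point of this cube, and hence on all of it. On each line through the cube in the $j$th direction, the condition $|\partial_i\phi|\le\delta_0$ then defines an interval of length $O(\delta_0)$. Summing over the cubes gives \eqref{e:osc4}.

Taking $\delta=1$ in \eqref{e:osc4} and using \eqref{e:osc3}, we obtain \eqref{e:osc1}. For \eqref{e:osc2} take $\delta=tM/p$, and note that $\delta_0/\delta=M^{\epsilon-2}p^{1/2}/t\le M^{\epsilon-1}/t$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:mean}}
For $\eta\ge1$, the number of $h\in L_t$ with $|h|\le\eta$ is
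$$
N(\eta)\asymp t^4\eta^2(1+\eta/t)(1+\eta/t^3).
$$
In particular $N(1)\asymp t^4$ and $N(M)\asymp M^4+t^3M^3$. The bound to be proved is thus $\mathcal I\ll M^\epsilon t^4N(M)$. By symmetry we may suppose that $|h|\le|l|$.

\subsubsection{The contribution of $|h|\le1$}
The trivial bound $I(h,l)\ll1$ gives $N(1)N(M)\ll t^4N(M)$.

\subsubsection{The contribution of $|h|>1$ and $|h||l|<tM$}
Consider dyadic ranges $|h|\asymp\eta_1$ and $|l|\asymp\eta_2$, where $1\le\eta_1\le\eta_2\le M$ and $\eta_1\eta_2\ll tM$. Since $\eta_1^2\ll tM$ and $t\le M$, we have
$$
N(2\eta_1)\ll t^4\eta_1^2(1+\eta_1/t)^2\ll t^3M\eta_1^2,\qquad N(2\eta_2)\ll(\eta_2/M)^2N(M).
$$
By \eqref{e:osc1}, each of the $O(\log^2M)$ pairs of ranges contributes
$$
\ll M^{\epsilon-2}t^3(\eta_1\eta_2)^{3/2}N(M)\ll M^\epsilon(t/M)^{1/2}\,t^4N(M),
$$
which is acceptable.

\subsubsection{The contribution of $|h|>1$ and $|h||l|\ge tM$}
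Here we use \eqref{e:osc2}. There are $O(M^{12})$ pairs, so the term $M^{-10}$ is harmless. The other term contributes at most a constant times
\begin{equation}\label{e:count}
\frac{M^\epsilon}{tM}\sup_{x\in\cK'}\#\big\{(h,l)\in L_t^2:\ |h|,|l|\le M,\ |f'''_x(h,l)|\le2tM\big\}.
\end{equation}
Surround each pair counted here by a cube of side $t$ in $V^2$. On these cubes we have $|h|,|l|\le2M$ and $|f'''_x(h,l)|\ll tM$. By scaling and Proposition \ref{prop:deriv}(b), their union has volume $\ll M^8(t/M)^{4-\epsilon}$. A cube of side $t$ in $V$ contains $O(t^6)$ points of $L_t$, so no point of $V^2$ is covered more than $O(t^{12})$ times. Each cube has volume $t^8$, and the number of pairs is therefore
$$
\ll t^{12}\cdot t^{-8}\cdot M^8(t/M)^{4-\epsilon}\ll t^8M^{4+\epsilon}.
$$
Thus \eqref{e:count} is $\ll t^7M^{3+\epsilon}$. \qed

\medskip
The proofs of Proposition \ref{prop:lattice}, Proposition \ref{prop:exp} and Theorem \ref{thm:main} are now complete.

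\section{The contribution of the reducible forms}\label{s:red}

To pass from Theorem \ref{thm:main} to Theorem \ref{thm:orders} we need the following count. Note that $15/28<4/7$.

\begin{prop}\label{prop:red}
The number of $GL_2(\Z)$-classes of reducible forms with $0<\pm P(x)\le X$, each weighted by the inverse of the order of its stabilizer, is
$$
\frac{\pi^2}{24}X+O(X^{15/28+\epsilon}).
$$
\end{prop}

\subsection{Roots of quadratic congruences}
For $a\ge1$ and $D\ne0$, let $\varrho(a,D)$ be the number of $b$ modulo $2a$ with $b^2\equiv D\pmod{4a}$. The standard bound $\varrho(a,D)\ll a^\epsilon(a,D)^{1/2}$ gives
\begin{equation}\label{e:squares}
\sum_{a\le A}\sum_{k\le K}\varrho(a,k^2)\ll A^\epsilon\sum_{a\le A}\sum_{k\le K}(a,k)\ll(AK)^{1+\epsilon}.
\end{equation}
A prime on a sum over $n$ will mean that the terms in which $\pm n$ is a square are left out.

\begin{lem}\label{lem:rho}
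For $Y>0$ we have
\begin{equation}\label{e:rho1}
\sum_{n\le Y}\varrho(a,\pm n)=\tfrac12Y+O(a^{1/2+\epsilon}).
\end{equation}
For each non-square $D$ there is a constant $\kappa_D$ such that, for $A\ge1$,
\begin{equation}\label{e:rho2}
\sum_{a\le A}\varrho(a,D)=\kappa_DA+O\big(A^{1/2+\epsilon}|D|^{1/4+\epsilon}\big).
\end{equation}
These constants satisfy
\begin{equation}\label{e:rho3}
K(Y):=\sideset{}{'}\sum_{n\le Y}\kappa_{\pm n}=\tfrac12Y+O(Y^{5/8+\epsilon}).
\end{equation}
\end{lem}

\begin{proof}
The function $\varrho(a,\cdot)$ has period $4a$ and mean $1/2$. Its finite Fourier transform at $k$ is the Gauss sum
$$
\tfrac12\sum_{b\bmod4a}e(kb^2/4a)\ll\big(a\,(k,4a)\big)^{1/2}.
$$
Completing the sum gives \eqref{e:rho1}.

For \eqref{e:rho2} we may suppose that $D=D_0k^2$ with $D_0$ fundamental, since otherwise $\varrho(a,D)=0$. By \cite[Proposition 3]{Za},
$$
\sum_{a\ge1}\frac{\varrho(a,D)}{a^s}=\frac{\zeta(s)L(s,\chi_{D_0})}{\zeta(2s)}\sum_{d\mid k}\frac{\mu(d)\chi_{D_0}(d)}{d^s}\sigma_{1-2s}(k/d).
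$$
For $\Re s\ge\frac12+\epsilon$, the finite sum is $O(|D|^\epsilon)$ and $1/\zeta(2s)$ is bounded. Apply Perron's formula at the half-integer $\lfloor A\rfloor+\frac12$, truncated at height $(2A|D|)^{10}$, and move to $\Re s=\frac12+\epsilon$. The pole at $s=1$ has residue $\kappa_D\ll|D|^\epsilon$. The horizontal segments are negligible by the convexity bound. On the new line, the approximate functional equation and the mean value theorem for Dirichlet polynomials give, for $\tau\ge1$,
$$
\int_{|\Im s|\le\tau}|\zeta(s)|^2|ds|\ll\tau,\qquad
\int_{|\Im s|\le\tau}|L(s,\chi_{D_0})|^2|ds|\ll(\tau|D|^{1/2})^{1+\epsilon}.
$$
Now \eqref{e:rho2} follows from Cauchy--Schwarz.

The estimate \eqref{e:rho3} is trivial for $Y<1$. For $Y\ge1$, evaluate the sum of $\varrho(a,\pm n)$ over $a\le A$ and $n\le Y$ in two ways, once by \eqref{e:rho1} and once by \eqref{e:squares} and \eqref{e:rho2}. Dividing by $A$, we obtain
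$$
K(Y)-\tfrac12Y\ll(AY)^\epsilon\big(A^{1/2}+A^{-1/2}Y^{5/4}+Y^{1/2}\big).
$$
The choice $A=Y^{5/4}$ gives \eqref{e:rho3}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:red}}
We first count forms together with a rational root. Moving the root to $v=0$, we are led to the forms $v(au^2+buv+cv^2)$, of discriminant $a^2(b^2-4ac)$, taken modulo a triangular subgroup of $GL_2(\Z)$. The unipotent part of this subgroup has index $4$. It acts freely, and changes $b$ by multiples of $2a$. Allowing for the sign of $a$, the weighted count is $\frac12R(X)$, where
$$
R(X)=\sum_{a^2n\le X}\varrho(a,\pm n).
$$
A reducible form has only one rational root unless its discriminant is a square. By \eqref{e:squares} and a dyadic subdivision, the squares contribute $O(X^{1/2+\epsilon})$. So it is enough to prove that $R(X)=\frac12\zeta(2)X+O(X^{15/28+\epsilon})$.

Let $A=X^{5/14}$ and $Y=X^{2/7}$, so that $A^2Y=X$. By \eqref{e:rho1}, the terms with $a\le A$ give
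$$
\frac{\zeta(2)}2X-\frac X{2A}+O(Y+A^{3/2+\epsilon}).
$$
By \eqref{e:rho2}, the terms with $a>A$ give
$$
\sideset{}{'}\sum_{n\le Y}\kappa_{\pm n}\big(\sqrt{X/n}-A\big)+O(X^{1/4+\epsilon}Y+X^{1/2+\epsilon}).
$$
By partial summation and \eqref{e:rho3}, the last sum equals
$$
\frac{\sqrt X}2\int_0^YK(y)y^{-3/2}\,dy=\frac X{2A}+O(X^{1/2}Y^{1/8+\epsilon}).
$$
The terms $X/2A$ cancel, and $A^{3/2}=X^{1/4}Y=X^{1/2}Y^{1/8}=X^{15/28}$. \qed

\subsection{Proof of Theorem \ref{thm:orders}}
Subtract Proposition \ref{prop:red} from the case $\Phi=1$ of Theorem \ref{thm:main}. By (R4), removing the weights from the irreducible classes changes their count by $O(X^{1/2})$. Their number is therefore $c_1X+c_2X^{5/6}+O(X^{4/7+\epsilon})$ for some constants $c_1$ and $c_2$. These must agree with the constants in the formula of Davenport and Shintani, which we have taken from \cite[Theorem 5]{BST}. \qed

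\section{Sieving in short intervals}\label{s:sieve}

Fix a sign and a small $\epsilon>0$. Let $X^{4/7+\epsilon}\le H\le X$, and put $\theta=4/7+\epsilon/2$, so that $X^\theta=o(H)$. In this section a count of cubic rings is always weighted by $1/|\Aut R|$, a number between $1/6$ and $1$. For $q\ge1$, let $\cR(q)$ be the count of the rings with $X/q<\pm\Disc R\le(X+H)/q$. Theorem \ref{thm:main} gives
\begin{equation}\label{e:upper}
\cR(q)\ll H/q+(X/q)^\theta,
\end{equation}
and for $q>2X$ this holds because the left side is zero. The sieve below is that of Davenport and Heilbronn. It works in a short interval because the second term of \eqref{e:upper} can be summed over all squares $q$.

\begin{lem}\label{lem:tail}
Let $z\ge2$. Among the cubic rings with $X<\pm\Disc R\le X+H$, the count of those that are non-maximal at some prime $p>z$ is $O(Hz^{-1/2}+X^\theta)$. The same bound holds for those that are maximal, and totally ramified at some prime $p>z$.
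\end{lem}

\begin{proof}
By (R2) and \eqref{e:upper}, the count of the rings that are non-maximal at $p$ is
$$
\ll\cR(p^2)+\cR(p^4)+p\,\cR(p^6)\ll Hp^{-2}+X^\theta p^{-8/7}.
$$
Summing over $p>z$ proves the first assertion.

A maximal ring that is totally ramified at some prime is the ring of integers of a cubic field. The cyclic fields contribute $O(X^{1/2})$, by (R4). By (R3) the others have discriminant $k^2D$ with $k>z$. For given $k$ and $D$, they are determined by subgroups of index $3$ in the ray class group of $\Q(\sqrt D)$ modulo $k$, and so there are $O(9^{\omega(k)}h_3(D))$ of them. Here $\omega(k)$ is the number of primes dividing $k$.

Moreover $h_3(D)\le2a^\pm(|D|)$. Indeed, the cubic fields of discriminant $D$ contribute $(h_3(D)-1)/2$ to $a^\pm(|D|)$, and the product of $\Z$ with the ring of integers of $\Q(\sqrt D)$ contributes $1/2$. The non-cyclic fields therefore number
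$$
\ll\sum_{k>z}9^{\omega(k)}\cR(k^2)\ll\sum_{k>z}9^{\omega(k)}\big(Hk^{-2}+X^\theta k^{-8/7}\big)\ll Hz^{-1/2}+X^\theta,
$$
as required.
\end{proof}

\subsection{Proof of Theorem \ref{thm:short} and Corollary \ref{cor:main}}
Let $\mathcal M$ be the count of the maximal cubic rings with $X<\pm\Disc R\le X+H$. Let $\Phi_z$ be the indicator function of the rings that are maximal at all $p\le z$. By (R1) it is a congruence weight. Theorem \ref{thm:main} and Lemma \ref{lem:tail} give
$$
\mathcal M=\rho_1^\pm(\Phi_z)H+O(Hz^{-1/2})+O_z(HX^{-1/6}+X^\theta).
$$
The densities $\rho_1^\pm(\Phi_z)$ are non-negative and non-increasing in $z$, so they have a limit $c$. Letting first $X$ and then $z$ tend to infinity, we find that $\mathcal M=(c+o(1))H$, uniformly in $H$.

For $X\ge1$, a maximal ring in our range is either the ring of integers of a cubic field, or the product of $\Z$ with that of a quadratic field. The rings of the second kind have weight $1/2$, and their number is given by the classical formula
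\begin{equation}\label{e:quad}
\#\{D\text{ fundamental}:X<\pm D\le X+H\}=\frac3{\pi^2}H+O(X^{1/2}).
\end{equation}
The rings of the first kind have weight $1$, with $O(X^{1/2})$ exceptions. Hence the number of cubic fields is $(c'+o(1))H$, where $c'=c-3/(2\pi^2)$ does not depend on $X$ or $H$. Taking $H=X$ and comparing with the first theorem of Davenport and Heilbronn \cite{DH}, we see that $c'=C^\pm/(12\zeta(3))$. This is \eqref{e:fields}.

Now repeat the argument with the rings that are maximal and not totally ramified at every $p\le z$, using both parts of Lemma \ref{lem:tail}. We find that the count of the maximal, nowhere totally ramified rings is $(c''+o(1))H$ for some constant $c''$. By (R3), this count is exactly
$$
\sum_{X<\pm D\le X+H}\Big(\frac{h_3(D)-1}2+\frac12\Big)=\frac12\sum_{X<\pm D\le X+H}h_3(D).
$$
The case $H=X$ and the second theorem of Davenport and Heilbronn show that $2c''=(3+C^\pm)/\pi^2$. This is \eqref{e:torsion}.

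Finally, \eqref{e:torsion} and \eqref{e:quad} show that the mean of $h_3(D)-1$ over the interval is $C^\pm/3+o(1)$. Whenever $3$ divides the class number we have $h_3(D)-1\ge2$, so this happens for a proportion at most $C^\pm/6+o(1)$ of the fields. The corollary follows. \qed

\end{document}
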